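\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notcon}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\mcB}{\mathcal{B}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcD}{\mathcal{D}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcJ}{\mathcal{J}}
\newcommand{\mcK}{\mathcal{K}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\mcN}{\mathcal{N}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcS}{\mathcal{S}}
\newcommand{\mcT}{\mathcal{T}}
\newcommand{\mcU}{\mathcal{U}}
\newcommand{\mcY}{\mathcal{Y}}

\title{Cone structures and the numerical characterization of quadrics}
\author{Claude}
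\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a Fano manifold of dimension $n\geq 3$ and Picard number one. We prove that if all rational curves through one point of $X$ have anti-canonical degree at least $n$, then $X$ is a projective space or a quadric. This characterization was formulated by Miyaoka, whose proof has a gap. It was known when the bound holds for every rational curve on $X$, and when the variety of minimal rational tangents is smooth. Together with a theorem of Casagrande and Druel, it classifies the Fano manifolds of arbitrary Picard number which satisfy the bound. The proof uses a cone structure whose fibers are allowed to be singular and to vary. The vanishing of its characteristic torsion gives a conservation law which prevents multivalued vector fields from branching. We construct such a vector field from the curves of degree $2n$ through two general points. To exclude poles, we show that a tail of a degenerating rational curve can be transplanted to another free curve, even when the deformations of the tail are obstructed.
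\end{abstract}

\noindent\textbf{Keywords.} cone structures, conic connections, varieties of minimal rational tangents, Fano manifolds, quadrics, stable maps

\smallskip
\noindent\emph{Mathematics Subject Classification (2020):} Primary 14J45; Secondary 14M22, 53C56

\section*{Introduction}

All varieties are defined over $\C$, and all manifolds and maps are holomorphic. Projectivizations parametrize one-dimensional subspaces. A \emph{rational curve} on a projective manifold $X$ is a nonconstant morphism $f:\BP^1\to X$, and its \emph{degree} is always the anti-canonical degree $\deg f^*(-K_X)$. The curve is \emph{free} if $f^*TX$ is globally generated, and \emph{very free} if $f^*TX$ is ample. We write $Q^n$ for the smooth quadric of dimension $n$.

By Mori's theorem \cite{Mori}, every point of an $n$-dimensional Fano manifold lies on a rational curve of degree at most $n+1$. Cho, Miyaoka and Shepherd-Barron \cite{CMSB} (see also \cite{Keb2}) showed that only $\BP^n$ needs the full bound: if all rational curves through a general point have degree at least $n+1$, then $X\cong\BP^n$. We settle the next case.

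\begin{thm}\label{t.main}
Let $X$ be a Fano manifold of dimension $n\geq 3$ and Picard number one. Assume that there is a point of $X$ such that every rational curve through it has degree at least $n$. Then $X$ is isomorphic to $\BP^n$ or to $Q^n$.
\end{thm}

For a general point, this statement is part of Miyaoka's numerical characterization of quadrics \cite{Miy}. Dedieu and H\"oring \cite{DH} pointed out a gap in his proof. They obtained the conclusion under the stronger assumption that \emph{all} rational curves on $X$ have degree at least $n$. Hwang \cite{Hw13} obtained it for $n\geq 4$ when the variety of minimal rational tangents (VMRT) at a general point is a smooth hypersurface. Without such additional assumptions, Li and Miao \cite{LM} proved the inequality $(-K_X)^n\leq 2n^n$ for $X\not\cong\BP^n$. This inequality stands in for the missing classification in the recent work of Li, Miao and Zhang \cite[Theorem 5.1 and Remark 5.2]{LMZ}.

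The case of higher Picard number was settled by Casagrande and Druel \cite{CD}. Theorem \ref{t.main} therefore completes the following classification.

\begin{cor}\label{c.main}
Let $X$ be a Fano manifold of dimension $n\geq 3$. Then every point of $X$ lies on a rational curve of degree at most $n-1$, unless $X$ is $\BP^n$, $Q^n$, or the blow-up of $\BP^n$ along a smooth subvariety of codimension two and degree at most $n$ contained in a hyperplane.
\end{cor}

Suppose that $X\not\cong\BP^n$ in Theorem \ref{t.main}. Then the tangent directions of the rational curves of degree $n$ through a general point $z$ form a hypersurface in $\BP T_zX$. There are two difficulties.
\begin{itemize}
\item[(I)] This hypersurface may be singular or reducible, and its projective type may depend on $z$. Singular hypersurfaces do occur as VMRTs in higher Picard number \cite{CD}.
\item[(II)] Nothing is assumed about the curves of degree less than $n$. They may cover divisors, move in families of excess dimension and have obstructed deformations.
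\end{itemize}
The hypothesis of \cite{Hw13} removes (I), and that of \cite{DH} removes (II).

Our treatment of (I) is phrased in the terminology of Hwang and Neusser \cite{HN}. They approach recognition problems through torsion invariants of a conic connection, which make sense whatever the fibers of the cone structure are. In their setting the fibers are homogeneous and the invariants are compared with the curvature of a parabolic geometry. We have no such geometry, but the characteristic torsion still vanishes. This allows us to transport a conormal vector of the cone along each curve of the connection. The pairing of this covector with a vector field defined on a finite cover of $X$ is constant, and we deduce that such a vector field cannot branch at general points of $X$. Pairings of this kind were used by Hwang and Mok \cite{HM04} to prove the rigidity of surjective morphisms; see also \cite{HKP}.

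To produce a finite cover with a vector field we consider, as Miyaoka did, the curves of degree $2n$ through two general points $x$ and $y$. The main task is to show that the evaluation map of this family is birational. For $\BP^n$, the analogous step in \cite{CMSB, Keb2} examines the inverse image of a minimal curve. Our observation is that the reparametrizations fixing $x$ and $y$ define a vector field on the universal curve, which descends to the Stein factorization of the evaluation map. Its integral curves are the members of the family. Hence it must branch wherever the cover does.

This vector field is holomorphic only if no member of the family has a tail, and here (II) enters. A tail need not be smoothable in the sense of the usual theory of combs \cite[II.7]{Kol}. We show, however, that once it has been smoothed on one free curve, it can be transplanted to other free curves. The idea is to use the given family, rather than $X$, as the target along the tail. The transplanted curves have degrees which bend-and-break rules out.

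Section \ref{s.cone} contains the local statement on cone structures. In Section \ref{s.curves} we study rational curves of small degree and apply the local statement to the VMRT-structure. Section \ref{s.tails}, which can be read independently, treats the transplanting of tails. In Section \ref{s.conics} we study the curves of degree $2n$ and prove Theorem \ref{t.main} and Corollary \ref{c.main}.

\tableofcontents

\section{Cone structures of codimension one}\label{s.cone}

We recall some terminology from \cite[Section 1]{HN}. We allow immersed fibers, so that it applies to a dense part of a singular VMRT.

\subsection{Conic connections and parallel conormals}

\begin{defin}\label{d.cone}
Let $M$ be a complex manifold of dimension $n$.
\begin{itemize}
\item[(1)] A \emph{cone structure of codimension one} on $M$ is a manifold $\mcC$ of dimension $2n-2$ with an immersion $\mcC\to\BP TM$ such that the projection $\varpi:\mcC\to M$ is a submersion.
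\item[(2)] A point $u\in\mcC_z:=\varpi^{-1}(z)$ determines a line $\hat u\subset T_zM$ and a hyperplane $\widehat T_u\subset T_zM$, the affine tangent space of $\mcC_z$ at $u$. Their inverse images under $T\varpi$ form distributions $\mcD^{-1}\subset\mcD^{-2}\subset T\mcC$.
\item[(3)] A \emph{conic connection} is a line subbundle $\mcF\subset\mcD^{-1}$ complementary to $\ker T\varpi$. It is \emph{characteristic} if its characteristic torsion vanishes, which means that $[\mcF,\mcD^{-2}]\subset\mcD^{-2}$.
\end{itemize}
\end{defin}

\begin{defin}\label{d.conormal}
A \emph{conormal} at $u\in\mcC_z$ is an element of $T_z^*M$ which vanishes on $\widehat T_u$. Pulling back by $\varpi$ identifies the conormals with the line bundle $\mcN\subset T^*\mcC$ annihilating $\mcD^{-2}$. If $\mcF$ is characteristic, then the Lie derivative along sections of $\mcF$ preserves $\mcN$ and defines a connection on $\mcN$ along each leaf of $\mcF$. Its flat sections are called \emph{parallel conormals}.
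\end{defin}

\subsection{Conserved vector fields}

\begin{defin}\label{d.conserved}
Let $\mcC$ be a cone structure of codimension one on $M$ with a characteristic conic connection $\mcF$, and let $g:Y\to M$ be a holomorphic map. A section $\xi$ of $g^*TM$ is \emph{conserved} if, for every disc $c$ in a leaf of $\mcF$ and every parallel conormal $p$ along $c$, the function $\langle p,\xi\rangle$ is constant on each holomorphic disc in $c\times_MY$.
\end{defin}

\begin{prop}\label{p.local}
In Definition \ref{d.conserved}, suppose that $g$ is given near $0\in Y$ by $g(t,y)=(t^m,y)$, with $t\in\C$ and $y\in\C^{n-1}$. Put $z=g(0)$ and $\gamma(t,y)=(e^{2\pi i/m}t,y)$. Assume that there are $u_1,\dots,u_n\in\mcC_z$ such that
\begin{itemize}
\item[(1)] the lines $\hat u_i$ are transversal to the hypersurface $\{t=0\}\subset M$;
\item[(2)] $\widehat T_{u_1}\cap\dots\cap\widehat T_{u_n}=0$.
\end{itemize}
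Then every conserved section $\xi$ satisfies $\xi\circ\gamma=\xi$ near $0$.
\end{prop}

\begin{proof}
Let $r\in Y$ be close to $0$. Choose $u_i'\in\mcC_{g(r)}$ close to $u_i$, so that (2) holds for the $u_i'$. By (1), a piece of the leaf through $u_i'$ projects to a graph $y=\varphi_i(t)$ over a disc $|t|<\varepsilon$ independent of $r$. The inverse image of this graph is the disc $t\mapsto(t,\varphi_i(t^m))$, which contains both $r$ and $\gamma(r)$. Since $\xi$ is conserved, $\xi(\gamma(r))-\xi(r)$ lies in $\widehat T_{u_i'}$ for every $i$. Hence it is zero.
\end{proof}

\section{Rational curves of small degree}\label{s.curves}

\subsection{Free curves and stable maps}

\begin{notcon}\label{n.X}
In Sections \ref{s.curves} and \ref{s.conics}, $X$ is a Fano manifold of dimension $n\geq3$ and Picard number one, different from $\BP^n$, on which every free rational curve has degree at least $n$. We write $\overline M_{0,k}(X,d)$ for the stack of stable maps of genus zero and degree $d$ with $k$ markings.
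\end{notcon}

The following facts are standard; see \cite[II.3]{Kol}, \cite[Chapter 4]{Deb} and \cite{FP}.

\begin{lem}\label{l.standard}
\leavevmode
\begin{itemize}
\item[(1)] There is a dense Zariski open subset $X^\circ\subset X$ such that every rational curve of degree at most $2n$ meeting $X^\circ$ is free.
\item[(2)] For general $(x,y)\in X\times X$, every rational curve of degree at most $2n$ through $x$ and $y$ is very free. In particular, it has degree at least $n+1$.
\item[(3)] A general deformation of a free curve avoids a given subvariety of codimension at least two and meets a given reduced divisor transversally. A general deformation of a very free curve is an embedding.
\item[(4)] At a stable map all of whose components are free or contracted, $\overline M_{0,k}(X,d)$ is smooth of dimension $d+n-3+k$. Such a map is a limit of maps with irreducible source.
\end{itemize}
\end{lem}

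We fix $X^\circ$ as in (1). Every rational curve of degree less than $n$ is then contained in $X\setminus X^\circ$.

\begin{lem}\label{l.marking}
Consider a stable map of genus zero with two markings, which are sent to distinct points $x$ and $y$. If only one non-contracted component has image meeting $\{x,y\}$, then this component carries both markings.
\end{lem}

\begin{proof}
Otherwise one marking, say the one sent to $x$, lies on a maximal connected contracted subcurve. This subcurve does not carry the other marking. By stability it meets at least two non-contracted components, and both pass through $x$.
\end{proof}

\subsection{A gap in the degrees}

The next statement is a form of Mori's bend-and-break; compare \cite{Miy}.

\begin{prop}\label{p.gap}
No rational curve meeting $X^\circ$ has degree $d$ with $n+2\leq d\leq 2n-1$.
\end{prop}

\begin{proof}
Let $f$ be such a curve. It is birational onto its image, because the image has degree at least $n$. We may assume that $x=f(0)$ and $y=f(\infty)$ are distinct points of $X^\circ$. The deformations of $f$ which keep these two values form a space of dimension at least $d-n\geq2$ by \cite[II.1.7]{Kol}. Hence the image of $f$ moves. We obtain a family of two-pointed stable maps over a smooth projective curve whose general member is irreducible and which sweeps out a surface in $X$.

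The two marked sections $\sigma_x,\sigma_y$ are disjoint and are contracted to $x$ and $y$. By the Hodge index theorem on a resolution of the total space, $\sigma_x^2<0$ and $\sigma_y^2<0$.

Since $d<2n$, each member has only one non-contracted component meeting $\{x,y\}$. By Lemma \ref{l.marking} it carries both markings. Contracting all other components of the fibers gives a $\BP^1$-bundle and does not change a neighborhood of $\sigma_x\cup\sigma_y$. Disjoint sections of a $\BP^1$-bundle satisfy $\sigma_x^2+\sigma_y^2=0$, a contradiction.
\end{proof}

\subsection{The VMRT-structure}

Since $X\not\cong\BP^n$, there is a free curve of degree $n$ by \cite{CMSB}. Let $\mcK$ be an irreducible component of the normalized space of rational curves containing one. Members of $\mcK$ through a point of $X^\circ$ cannot degenerate to reducible or non-reduced cycles. Thus $\mcK$ is a family of minimal rational curves. A member $f$ is \emph{unbendable} if
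\[
f^*TX\cong\mcO(2)\oplus\mcO(1)^{\oplus(n-2)}\oplus\mcO .
\]
In that case we write $T^+$ for the sum of the positive summands. We quote the following results from \cite[Theorems 3.3 and 3.4]{Keb1}, \cite[Theorem 1]{HM04} and \cite[Section 1]{Hw01}.

\begin{thm}\label{t.vmrt}
\leavevmode
\begin{itemize}
\item[(1)] For general $z\in X$, the normalized space $\mcK_z$ of members through $z$ is smooth and projective of pure dimension $n-2$. All its members are immersed at $z$, and a general member of each component is unbendable. They sweep out a divisor $D_z\subset X$.
\item[(2)] The tangent map $\mcK_z\to\BP T_zX$ is a finite morphism, birational onto a hypersurface $Z_z$, the VMRT at $z$.
\item[(3)] Let $\mcC$ be the universal family over the open set $\mcK^\circ\subset\mcK$ of unbendable members. The tangent map $\mcC\to\BP TX$ is a cone structure of codimension one, and $\widehat T_u$ is the fiber of $T^+$ at $u$.
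\end{itemize}
\end{thm}

The first assertion of the next lemma is proved in \cite{HM04} and \cite[Section 3]{HN}. We give an argument which also identifies the parallel conormals.

\begin{lem}\label{l.char}
The fibers of $\mcC\to\mcK^\circ$ are the leaves of a characteristic conic connection. The parallel conormals along a member $f$ are the elements of $H^0(\BP^1,f^*T^*X)\cong\C$.
\end{lem}

\begin{proof}
The tangent space of $\mcK^\circ$ at $f$ is the space of sections of the normal bundle of $f$. The image of such a section in $f^*TX/T^+\cong\mcO$ vanishes at one point if and only if it vanishes identically. Hence $\mcD^{-2}$ is the inverse image of a hyperplane distribution on $\mcK^\circ$, whose annihilator at $f$ is $H^0(\BP^1,f^*T^*X)$. Forms pulled back from $\mcK^\circ$ have zero Lie derivative along the fibers. This proves both assertions.
\end{proof}

The next lemma is known to experts; the arguments come from \cite{HM04, Ara, Hw07}. A hyperplane counts as a cone.

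\begin{lem}\label{l.notcone}
For general $z\in X$, no irreducible component of $Z_z$ is a cone.
\end{lem}

\begin{proof}
Suppose the contrary. Since the universal family over $\mcK$ is irreducible, every component $Z$ of $Z_z$ is then a cone for general $z$.

We first show that $Z$ is a hyperplane. Let $V\subset\mcK_z$ be its normalization and let $A$ be the pull-back of $\mcO(1)$ to $V$, which is ample. The lines through a vertex of $Z$ lift to a dominating family of rational curves $l$ through a fixed point of the manifold $V$, with $A\cdot l=1$. A general one is very free, so $-K_V\cdot l\geq\dim V+1$. Thus $K_V+(\dim V)A$ is not nef. By \cite[Theorem 7.2.1]{BS}, this happens only for $(V,A)\cong(\BP^{n-2},\mcO(1))$.

The universal $\BP^1$-bundle over $V$ has a section with normal bundle $A^{-1}$ which is contracted to $z$. Hence it is the blow-up of $P=\BP^{n-1}$ at a point. The evaluation map descends to a finite morphism $\nu:P\to X$ with $\nu^*K_X\cong K_P$. Taking the wedge product with $\det TP$ gives a homomorphism
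\[
\omega:\nu^*TX\longrightarrow K_P\otimes\nu^*K_X^{-1}\cong\mcO_P,
\]
whose kernel is $TP$ wherever $\nu$ is an immersion.

Fix $\nu$. A general member of $\mcK$ is the image of a line under another such morphism $\nu':P'\to X$. It meets the ample divisor $\nu(P)$ transversally, at a point $\nu(a)=\nu'(a')$ such that $\nu$ is an immersion at $a$. The fiber product $P\times_XP'$ has dimension at least $n-2\geq1$ at $(a,a')$. Choose an irreducible complete curve in it through that point. On this curve, $\omega\circ T\nu'$ is a nonzero homomorphism from the pull-back of $TP'$, which is ample, to the trivial line bundle. This is impossible.
\end{proof}

Let $X'\subset X^\circ$ be a dense Zariski open subset on which the conclusions of Theorem \ref{t.vmrt} and Lemma \ref{l.notcone} hold.

\begin{prop}\label{p.cover}
Let $g:Y\to X$ be a finite surjective morphism from a normal variety, and let $\xi\in H^0(Y,g^*TX)$. Let $R\subset Y$ be a prime divisor along which $g$ is ramified, with $g(R)\cap X'\neq\emptyset$. Then, near a general point of $R$, the section $\xi$ is invariant under the local deck transformations of $g$.
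\end{prop}

\begin{proof}
By Lemma \ref{l.char}, a parallel conormal $p$ is holomorphic on the whole of an unbendable curve. So $\langle p,\xi\rangle$ is constant on each irreducible component of the compact curve $\BP^1\times_XY$, and $\xi$ is conserved.

Near a general point of $R$ the map $g$ has the form required in Proposition \ref{p.local}, with $z\in X'$. A component $Z$ of $Z_z$ is not a cone. Hence its general points are not in the hyperplane $\BP T_z g(R)$, and the tangent hyperplanes at its general points have no common point. We can therefore choose $u_1,\dots,u_n$ as in Proposition \ref{p.local}.
\end{proof}

\section{Transplanting tails}\label{s.tails}

In this section $X$ is any projective manifold of dimension $n\geq 2$.

\subsection{Degenerations with a tail in a divisor}

\begin{notcon}\label{n.family}
Let $S$ be a polydisc with coordinates $(\tau,s)$, where $\tau\in\C$. Let $U\to S$ be a family of compact nodal curves of genus zero. We assume that the fibers over $\tau\neq0$ are smooth and that near each node $U$ has coordinates $(u,v,s)$ with $uv=\tau$. Each component $e$ of the central fiber $U_0$ then sweeps out a smooth divisor $R_e\subset U$ over $\{\tau=0\}$. Let $F:U\to X$ be a holomorphic map.

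Fix a component $\Lambda$ of $U_0$ and a connected component $\Gamma$ of $\overline{U_0\setminus\Lambda}$ on which $F$ is not constant. We call $\Gamma$ a \emph{tail} of $\Lambda$. Let $o$ be the node $\Lambda\cap\Gamma$ and put $w=F(o)$. Let $\Gamma^0$ be the maximal connected union of contracted components of $\Gamma$ containing $o$; it may be empty. Let $e_1,\dots,e_k$ be the non-contracted components of $\Gamma$ which meet $\Lambda\cup\Gamma^0$.
\end{notcon}

\begin{defin}\label{d.adapted}
The tail $\Gamma$ is \emph{adapted} to a prime divisor $E\subset X$ if the following conditions hold.
\begin{itemize}
\item[(1)] The point $w$ is a smooth point of $E$, and $F|_\Lambda$ is transversal to $E$ at $o$.
\item[(2)] For each $j$ we have $F(R_{e_j})\subset E$, and $F|_{R_{e_j}}$ has rank $n-1$ at a general point of $e_j$.
\item[(3)] Write $F^*E=\sum_e r_eR_e+H$, where no $R_e$ is a component of $H$. Then $H$ contains no component of $\Gamma$.
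\end{itemize}
\end{defin}

\begin{thm}\label{t.transplant}
Suppose that $\Gamma$ is adapted to $E$. Let $c:\BP^1\to X$ be a free curve with $c(0)=w$ which is transversal to $E$ at $0$. Then every open set meeting $c(\BP^1)$ meets a rational curve of homology class $c_*[\BP^1]+F_*[\Gamma]$.
\end{thm}

We do not assume that $H^1(\Gamma,F^*TX)=0$.

\subsection{Proof of Theorem \ref{t.transplant}}

The required curves will come from sections of an auxiliary fibration. We use the following standard fact.

\begin{lem}\label{l.section}
Let $\mcS$ be a smooth surface fibered over the $\tau$-disc in compact nodal curves $\mcS_\tau$ of genus zero. Let $\mcY\to\mcS$ be a submersion and let $\sigma_0$ be a section of it over $\mcS_0$. If $\mcT=\sigma_0^*T(\mcY/\mcS)$ is nef on each component of $\mcS_0$, then $\sigma_0$ is the limit of sections $\sigma_\tau$ over $\mcS_\tau$, $\tau\neq0$.
\end{lem}

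\begin{proof}
Induction on the number of components gives $H^1(\mcS_0,\mcT)=0$. The curve $\sigma_0(\mcS_0)\subset\mcY$ is a local complete intersection, and its normal bundle $N$ fits into an exact sequence
\[
0\to\mcT\to N\stackrel{d\tau}{\longrightarrow}\mcO\to0 .
\]
So $H^1(N)=0$ and $H^0(N)\to H^0(\mcO)$ is surjective. Hence the Douady space of $\mcY$ is smooth at this curve, and $\tau$ induces a submersion on it. Nearby curves are again sections over fibers of $\mcS$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.transplant}]
Choose coordinates $(t,y)\in\C\times\C^{n-1}$ on a ball $W$ centered at $w$ such that $E\cap W=\{t=0\}$. We shrink $S$ whenever necessary.

\smallskip
\textbf{Step 1: Coordinates along the tail.}
Put $\mcJ=\mcO_U(-\sum r_eR_e)\subset\mcO_U$. On $F^{-1}(W)$ the function $t\circ F$ is a section of $\mcJ$. By Definition \ref{d.adapted}(2), $r_e\geq1$ for $e=e_j$ and hence also for $e\subset\Gamma^0$. By transversality, $r_\Lambda=0$, and $r_e=1$ for the component $e$ of $\Gamma$ through $o$. Thus $\mcJ|_\Lambda=\mcO_\Lambda(-o)$ near $o$.

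For each $j$, choose three disjoint sections of $U\to S$, one through $\Lambda$ and two through $e_j$. They determine a map $v_j:U\to\BP^1$ taking the values $0,1,\infty$ on them. It is an isomorphism on $e_j$ and on the smooth fibers, and it is constant on the other components of $U_0$. Let $o_j\in e_j$ be the node on the side of $\Lambda$. Near $o_j$, the functions $(u_j,v_j,s)$ with $u_j=\tau/v_j$ are coordinates on $U$.

Put $z=1/v_j$ and write $F=G_j(z,\tau,s)$. The map $G_j$ is holomorphic for $\tau\neq0$ and near the points of $e_j$ which are not nodes. Choose $\rho$ so large that the disc $\{|z|\geq\rho\}\subset e_j$ around $o_j$ is mapped into $W$ and contains no other node. Since $F|_{e_j}$ is not constant, conditions (2) and (3) of Definition \ref{d.adapted} allow us to select $n-2$ of the coordinates $s$, denoted by $s'$, and to enlarge $\rho$ so that the following holds along the annulus $\{\rho\leq|z|\leq2\rho\}\subset e_j$:
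\begin{equation}\label{e.annulus}
t\circ G_j=\tau^{r_j}A_j\ \text{ with $A_j$ a unit},\qquad
\det\frac{\partial(y\circ G_j)}{\partial(z,s')}\neq0 .
\end{equation}
Here $r_j=r_{e_j}$. From now on the remaining coordinates $s$ are set to zero in $G_j$.

\smallskip
\textbf{Step 2: The auxiliary fibration.}
In the surface $U\cap\{s=0\}$, contract all components of $U_0$ outside
\[
\mcS_0=\Lambda\cup\Gamma^0\cup e_1\cup\dots\cup e_k .
\]
They form trees each of which meets $\mcS_0$ at one point. So the result is a smooth surface $\mcS$ with central fiber $\mcS_0$. Identify $(\Lambda,o)$ with the source $(\BP^1,0)$ of $c$ so that $t\circ c$ and $t\circ F|_\Lambda$ have the same derivative at $o$.

Cover $\mcS_0$ by $\Lambda^*=\Lambda\setminus\{o\}$, by the discs $\Delta_j=\{|z|<2\rho\}\subset e_j$, and by the union $I$ of $\Gamma^0$, the discs $\{|z|>\rho\}\subset e_j$ and a small disc around $o$ in $\Lambda$. There are no triple overlaps. Over thin neighborhoods of these sets in $\mcS$ we take the following fibrations, each with a map to $X$.
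\begin{itemize}
\item[(a)] Over $\Lambda^*$: the product with $X$, with its projection to $X$.
\item[(b)] Over $I$: the vector bundle $\mcJ\oplus\mcO^{\oplus(n-1)}$. The inclusion $\mcJ\subset\mcO$ maps it to $\C\times\C^{n-1}$, and we keep the open part which is sent into $W$.
\item[(c)] Over $\Delta_j$: the product with a small ball with coordinates $\zeta=(\zeta_1,\zeta_2,\zeta')\in\C\times\C\times\C^{n-2}$. For $\tau\neq0$ it is mapped to $X$ by
\[
(z,\tau;\zeta)\longmapsto G_j(z+\zeta_1,\,e^{\zeta_2}\tau,\,\zeta').
\]
\end{itemize}
Define $\sigma_0$ to be $c$ in (a) and $\zeta=0$ in (c). In (b), let it be $(t\circ c,y\circ c)$ on $\Lambda\cap I$ and $(t\circ F,y\circ F)$ on $\Gamma\cap I$, where the first entries are regarded as sections of $\mcJ$. These agree at $o$ by our choice of parametrization.

We glue the fibrations near $\sigma_0$ so that the maps to $X$ agree. On $\Lambda^*\cap I$ this is possible because $\mcJ=\mcO$ there. On $I\cap\Delta_j$, trivialize $\mcJ$ by $\tau^{r_j}$. The transition from (c) to (b) is
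\[
\zeta\longmapsto\Bigl(e^{r_j\zeta_2}A_j,\ y\circ G_j\Bigr)(z+\zeta_1,\,e^{\zeta_2}\tau,\,\zeta').
\]
It is holomorphic at $\tau=0$ as well, and it respects $\sigma_0$. At $\tau=0$ the second entry does not depend on $\zeta_2$, while the $\zeta_2$-derivative of the first entry is nonzero. By \eqref{e.annulus}, the transition is invertible near $\sigma_0$. After shrinking around $\sigma_0$, we obtain a submersion $\mcY\to\mcS$ with a section $\sigma_0$ over $\mcS_0$ and a holomorphic map
\[
\Phi:\mcY\cap\{\tau\neq0\}\to X .
\]

\smallskip
\textbf{Step 3: The bundle $\mcT=\sigma_0^*T(\mcY/\mcS)$ is nef on each component.}
It suffices to show on each component that the global sections generate a general fiber.

The bundle $\mcT|_\Lambda$ is the subsheaf of $c^*TX$ of sections tangent to $E$ at $o$. Let $q\neq o$. As $c$ is free, any vector at $q$ extends to a section of $c^*TX$. As $c$ is transversal to $E$, we can make this section tangent to $E$ at $o$ by adding the image of a vector field on $\Lambda$ vanishing at $q$.

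On a component of $\Gamma^0$ we have $\mcT=\mcJ\oplus\mcO^{\oplus(n-1)}$. The section $t\circ F$ of $\mcJ$ is not identically zero on it, by Definition \ref{d.adapted}(3).

On $e_j$, the vectors $\partial/\partial\zeta$ form a frame of $\mcT$ over $\Delta_j$. In the chart (b) they are the restrictions to $e_j$ of
\begin{equation}\label{e.frame}
\bigl(D(t\circ F),\,D(y\circ F)\bigr),\qquad D\in\{\partial_z,\ \tau\partial_\tau,\ \partial_{s'}\}.
\end{equation}
In the coordinates $(u_j,v_j,s)$, these vector fields $D$ are
\[
u_jv_j\partial_{u_j}-v_j^2\partial_{v_j},\qquad u_j\partial_{u_j},\qquad\partial_{s'} .
\]
They are holomorphic near $e_j\cap I$ and tangent to both components of $\{u_jv_j=0\}$. Hence they preserve the ideal $\mcJ$. So \eqref{e.frame} defines holomorphic sections of $\mcJ\oplus\mcO^{\oplus(n-1)}$ on $e_j\cap I$, and the frame extends to global sections of $\mcT|_{e_j}$.

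\smallskip
\textbf{Step 4: The new curves.}
Lemma \ref{l.section} gives sections $\sigma_\tau$. For small $\tau\neq0$, put $f_\tau=\Phi\circ\sigma_\tau:\mcS_\tau\cong\BP^1\to X$. These maps converge to $c$ on compact subsets of $\Lambda^*$. So they eventually meet any given open set which meets $c(\BP^1)$.

We compute the class of $f_\tau$ in $H_2(X,W)\cong H_2(X)$. Cut $\mcS_\tau$ along one circle in each overlap. The middle piece is mapped into $W$ and contributes nothing. The disc on the side of $\Lambda$ contributes $c_*[\BP^1]$. On the $j$-th of the remaining discs, $f_\tau$ is given by (c) with a small function $\zeta=\zeta(z)$. Scaling $\zeta$ to zero is a homotopy with boundary in $W$, from this disc to the disc $z\mapsto G_j(z,\tau,0)$ of the original family. The class of the latter is that of $e_j$ together with the components of $\Gamma$ which $e_j$ separates from $\Lambda$. The sum over $j$ is $F_*[\Gamma]$.
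\end{proof}

\section{Curves through two general points}\label{s.conics}

We return to Notation \ref{n.X}.

\subsection{Curves of degree $2n$ and their degenerations}

\begin{lem}\label{l.exist}
There is an irreducible component $\mcM$ of $\overline M_{0,2}(X,2n)$ which dominates $X\times X$ and whose general member is an embedded very free curve. It has dimension $3n-1$.
\end{lem}

\begin{proof}
For general $x$ and $y$, the ample divisors $D_x$ and $D_y$ intersect. So $x$ and $y$ are joined by a chain of two free curves of degree $n$. By Lemma \ref{l.standard}(4), this chain lies in a component whose general member is irreducible. There are finitely many components, so one of these dominates $X\times X$. The rest follows from Lemma \ref{l.standard}.
\end{proof}

\begin{lem}\label{l.types}
For general $(x,y)$, every member of $\mcM$ over $(x,y)$ is of one of the following types.
\begin{itemize}
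\item[(1)] An irreducible curve, birational onto its image.
\item[(2)] A chain of two curves of degree $n$, each birational onto its image and each carrying one marking.
\item[(3)] A very free curve $\Lambda$ of degree $n+1$ carrying both markings, with tails of total degree $n-1$.
\end{itemize}
\end{lem}

\begin{proof}
Suppose that two non-contracted components meet $\{x,y\}$. Then both have degree $n$, both are birational onto their images, and all other components are contracted. By Lemma \ref{l.standard}(2), neither passes through both points. So one passes through $x$ and the other through $y$. By stability, a contracted subcurve would have to meet both of them and carry a marking, which is impossible. This gives (2).

Otherwise Lemma \ref{l.marking} gives a component carrying both markings. Its degree is $n+1$ or $2n$ by Lemma \ref{l.standard}(2) and Proposition \ref{p.gap}. It is birational onto its image, since the image has degree at least $n+1$. This gives (3) or (1).
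\end{proof}

\begin{prop}\label{p.notail}
For general $(x,y)$, type (3) does not occur.
\end{prop}

\begin{proof}
Suppose that it does. Consider the locus in $\mcM$ of members having a node which does not separate the two markings. Locally it is a union of zero sets of smoothing parameters of nodes, so it has pure codimension one. By assumption it has a component $\mcB$ which dominates $X\times X$. A general member of $\mcB$ is of type (3).

Normalize a local chart of $\mcM$ and take a polydisc $S$ centered at a general point of a divisor over $\mcB$, with this divisor given by $\tau=0$. The nodes of the universal curve have equations $uv=\tau^m$. Resolving them inserts chains of contracted components and gives a family $F:U\to X$ as in Notation \ref{n.family}. Let $\Lambda$ be the component carrying the markings and let $\Gamma$ be one of its tails. The degree $a$ of $\Gamma$ satisfies $1\leq a\leq n-1$. Hence $\Gamma$ and its deformations over $\{\tau=0\}$ are mapped into $N:=X\setminus X^\circ$.

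We check that $\Gamma$ is adapted to a component of $N$. The space of two-pointed very free curves of degree $n+1$ is smooth of dimension $2n$. Since $\mcB$ dominates $X\times X$, the map sending $s$ to the component $\Lambda_s$ is a submersion to this space at a general point. So $F|_\Lambda$ is a general member of its family. By Lemma \ref{l.standard}(3), it meets $N$ only at smooth points of $N$ lying on divisorial components, and it does so transversally. Let $E$ be the component containing $w$. This gives condition (1) of Definition \ref{d.adapted}.

The point $w(s)$ at which the deformed tail is attached is the unique nearby intersection point of $\Lambda_s$ with $E$. Since $F|_\Lambda$ is free, $s\mapsto w(s)$ is a submersion to $E$. The divisor $R_{e_j}$ is irreducible and is mapped into $N$, which coincides with $E$ near $w$. Thus $F(R_{e_j})\subset E$. The deformations of the node $o_j$ are mapped to $w(s)$, so $F|_{R_{e_j}}$ has rank $n-1$ at $o_j$ and hence at a general point of $e_j$. This gives condition (2). Condition (3) holds because the center of $S$ is general in $\{\tau=0\}$.

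If $a=1$, apply Theorem \ref{t.transplant} to $c=F|_\Lambda$. We obtain a rational curve of degree $n+2$ meeting $X^\circ$. Since $n\geq3$, this contradicts Proposition \ref{p.gap}.

Suppose that $a\geq2$. The divisor $E$ is ample, so a general member of $\mcK$ meets it. By Lemma \ref{l.standard}(3), a general point of $E$ lies on a member of $\mcK$ which meets $X^\circ$ and is transversal to $E$. Since $w$ is general in $E$, we can take such a member through $w$ as $c$. Theorem \ref{t.transplant} gives a rational curve of degree $n+a$ meeting $X^\circ$. As $n+2\leq n+a\leq2n-1$, this again contradicts Proposition \ref{p.gap}.
\end{proof}

\subsection{The evaluation map}

\begin{notcon}\label{n.U}
Fix a general pair $(x,y)\in X'\times X'$. Let $\mcM_{x,y}$ be a connected component of the fiber of $\mcM$ over $(x,y)$. Let $\pi:\mcU\to\mcM_{x,y}$ be the universal curve, $\sigma_x$ and $\sigma_y$ its marked sections, and $\mu:\mcU\to X$ the evaluation map.
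\end{notcon}

By Proposition \ref{p.notail}, all members are of type (1) or (2). They have no nontrivial automorphisms and their components are free. Apply Lemma \ref{l.standard}(4) and generic smoothness to $\overline M_{0,2}(X,2n)$ and $\overline M_{0,3}(X,2n)$ over $X\times X$. It follows that $\mcM_{x,y}$ and $\mcU$ are projective manifolds of dimensions $n-1$ and $n$. A general member $C$ is embedded, and the tangent space of $\mcM_{x,y}$ at $C$ is $H^0(C,N_C(-x-y))$. Distinct embedded members have distinct images.

\begin{lem}\label{l.theta}
There is a holomorphic vector field $\theta$ on $\mcU$ which is tangent to the fibers of $\pi$ and does not vanish at the unmarked points of smooth fibers.
\end{lem}

\begin{proof}
Let $\omega_\pi$ be the relative dualizing sheaf. The line bundle $\omega_\pi(\sigma_x+\sigma_y)$ has degree zero on every component of every fiber, so it is pulled back from $\mcM_{x,y}$. Its restriction to $\sigma_x$ is trivial by adjunction. Hence $\omega_\pi\cong\mcO(-\sigma_x-\sigma_y)$. Take for $\theta$ the composition $\Omega^1_{\mcU}\to\Omega^1_\pi\to\omega_\pi\subset\mcO_{\mcU}$.
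\end{proof}

\begin{thm}\label{t.birational}
The evaluation map $\mu:\mcU\to X$ is birational.
\end{thm}

\begin{proof}
Let $\mcU\stackrel{h}{\to}Y\stackrel{g}{\to}X$ be the Stein factorization. Since $h_*\mcO_{\mcU}=\mcO_Y$, the derivation $\theta$ induces a derivation $\theta_Y$ of $\mcO_Y$. This is the infinitesimal form of Blanchard's lemma \cite{Bla}. Put
\[
\xi=Tg(\theta_Y)\in H^0(Y,g^*TX).
\]
Let $\mcU^\circ\subset\mcU$ be the dense open set of unmarked points of embedded members. Its fibers are mapped by $h$ to nonconstant integral curves of $\theta_Y$.

We show first that $h$ is birational. Suppose that $a,b\in\mcU^\circ$ are sent to the same smooth point of $Y$. By the uniqueness of integral curves, the members through $a$ and $b$ have the same image in $X$. Hence they coincide, and $a=b$ because they are embedded. It follows that $h$ is birational, $\dim Y=n$ and $g$ is surjective.

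Next we locate the ramification of $g$. For a general member $C$, the bundle $N_C(-x-y)$ has degree $2n-2-2(n-1)=0$. Its sections generate a general fiber because $\mu$ is dominant. So it is trivial, and $\mu$ is unramified at all unmarked points of $C$.

Suppose that $g$ is ramified along a prime divisor $R\subset Y$. The strict transform of $R$ in $\mcU$ is neither $\sigma_x$ nor $\sigma_y$, since these are contracted. By the previous paragraph it is a union of components of fibers of $\pi$. Each such component carries a marking. Thus $g(R)$ contains $x$ or $y$, and so it meets $X'$.

Let $\gamma$ be a nontrivial local deck transformation at a general point of $R$. By Proposition \ref{p.cover}, $\xi\circ\gamma=\xi$. Choose a general nearby point $r\notin R$, and write $r=h(a)$ and $\gamma(r)=h(b)$ with $a,b\in\mcU^\circ$. The two sheets of $g$ through $r$ and $\gamma(r)$ send $\theta_Y$ to the same vector field near $g(r)$. Therefore the members through $a$ and $b$ have the same image in $X$. Since $\mu(a)=\mu(b)$, we get $a=b$ as before. This contradicts $\gamma(r)\neq r$.

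Thus $g$ is unramified in codimension one. By purity of the branch locus it is \'etale. A Fano manifold is simply connected, so $g$ is an isomorphism.
\end{proof}

\subsection{Characterization of quadrics}

\begin{proof}[Proof of Theorem \ref{t.main}]
Let $x_0$ be the given point. The deformations of a free curve dominate $X$, so some limit of them is a cycle of rational curves containing $x_0$. Since $-K_X$ is ample, every free curve has degree at least $n$. If $X\not\cong\BP^n$, we are therefore in the setting of Notation \ref{n.X}.

In Notation \ref{n.U}, the class $\mu^*(-K_X)-n(\sigma_x+\sigma_y)$ has degree zero on every component of every fiber of $\pi$. So it equals $\pi^*\lambda$ for some $\lambda\in\operatorname{Pic}(\mcM_{x,y})$. Restricting to $\sigma_x$ gives $\lambda=n\psi$, where $\psi$ is the conormal bundle of $\sigma_x$. Hence
\[
\mu^*(-K_X)=n\,(\sigma_x+\sigma_y+\pi^*\psi)\quad\text{in }\operatorname{Pic}(\mcU).
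\]
Push this identity forward by $\mu$. By Theorem \ref{t.birational} we obtain $-K_X=nL$ for a line bundle $L$ on $X$, necessarily ample. By the theorem of Kobayashi and Ochiai \cite{KO}, an $n$-dimensional projective manifold with this property is $Q^n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.main}]
Suppose that some point lies on no rational curve of degree at most $n-1$. As above, every free curve has degree at least $n$. If the Picard number is one, Theorem \ref{t.main} applies. Otherwise $X\not\cong\BP^n$, so the least degree of a free curve is exactly $n$ by \cite{CMSB}. Casagrande and Druel \cite{CD} proved that a Fano manifold of dimension $n\geq3$ and Picard number at least two with this property is one of the listed blow-ups; see also \cite[Theorem 5.1(3)]{LMZ}.
\end{proof}

\begin{rem}
One may ask whether a Fano manifold of Picard number one is a quadric as soon as it has one family of minimal rational curves of degree $n$, with free curves of smaller degree allowed in other families. We do not prove this. Proposition \ref{p.cover} remains valid in that setting, but Proposition \ref{p.gap} uses the bound for all free curves.
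\end{rem}

\end{document}
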